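\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}
\newcommand{\prm}{\mathrm{pm}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}

\begin{document}

\title{Random perfect matchings in vertex-transitive bipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
P. Csikv\'ari showed that $\ln \prm(G_i)/v(G_i)$ has a limit whenever the vertex-transitive bipartite graphs $G_i$ converge in the sense of Benjamini and Schramm. We prove that the uniform random perfect matching of $G_i$ itself converges, provided that the limit graph $L$ does not have exactly two ends. The limit depends only on $L$, and all but an exponentially small fraction of the perfect matchings have its local statistics. We assume no planarity, periodicity, amenability or expansion. The concentration statement can fail when $L$ has two ends.

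We also prove that uniform random Eulerian orientations converge along any bounded degree sequence of Eulerian graphs whose limit is vertex-transitive and not two-ended. Finally, we show that Csikv\'ari's bound on the activity near close packing has the right order if and only if two independent samples of the limiting matching form an infinite path with positive probability.
\end{abstract}

\maketitle

\section{Introduction}

We study two questions about large vertex-transitive bipartite graphs. The first is whether the local structure of the graph determines the local structure of a typical perfect matching. The second is what the smallest zeros of the matching polynomial say about such a matching. Each question has its own part of the Introduction. Undefined notions can be found in Section~\ref{prelim}.

\subsection{The limit of random perfect matchings}
We write $\prm(G)$ for the number of perfect matchings of $G$, and $v(G)$ for the number of its vertices. We start from the following theorem.

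\begin{Th}[P. Csikv\'ari \cite{csi}]\label{Csikvari}
If the vertex-transitive bipartite graphs $G_i$ Benjamini--Schramm converge to a $d$--regular graph $L$ with matching measure $\rho_L$, then
$$\lim_{i\to\infty}\frac{\ln \prm(G_i)}{v(G_i)}=\int \ln|z|\,d\rho_L(z).$$
\end{Th}

This determines $\prm(G_i)$ up to a factor $e^{o(v(G_i))}$. It says nothing about ratios such as $\prm(G_i-\{u,v\})/\prm(G_i)$, the probability that a uniform perfect matching contains the edge $uv$. Several different phases could share the same entropy.

For matchings in which each uncovered vertex has weight $x>0$, this cannot happen: the Heilmann--Lieb theorem \cite{hei} gives a unique limit $\nu_x$ on $L$, see \cite{bls}. That argument breaks down at $x=0$. For doubly periodic planar bipartite graphs, the limiting perfect matchings are understood through the work of R. Burton and R. Pemantle \cite{bp}, S. Sheffield \cite{she}, and R. Kenyon, A. Okounkov and S. Sheffield \cite{kos}. Their tools, determinants and height functions, need planarity. N. Chandgotia, S. Sheffield and C. Wolfram \cite{csw} proved a large deviation principle on $\mathbb{Z}^3$, and left uniqueness of the limiting measure as a problem.

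We answer the question in the generality of Theorem~\ref{Csikvari}. Random matchings $M_i$ of $G_i$ \emph{converge locally} if, for each $r$, the $r$-ball around a uniform random vertex, with the edges of $M_i$ marked, converges in distribution. Recall that an infinite connected vertex-transitive graph has one, two or infinitely many ends, and that it has two exactly when it is roughly isometric to $\mathbb{Z}$.

\begin{Th}\label{main}
Let the vertex-transitive bipartite graphs $G_i$ Benjamini--Schramm converge to an infinite graph $L$ which is not two-ended.\\
(a) As $x\to0$, the measures $\nu_x$ converge to a measure $\mu_L$ on the perfect matchings of $L$.\\
(b) The uniform random perfect matching of $G_i$ converges locally to $\mu_L$.\\
(c) For every $r$ and $\varepsilon>0$ there is $c>0$ such that, for large $i$, all but an $e^{-cv(G_i)}$ fraction of the perfect matchings of $G_i$ have their statistics of marked $r$-balls within $\varepsilon$ of those of $\mu_L$.\\
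(d) If $L$ is amenable, then $\mu_L$ is tail trivial, and it is the only automorphism-invariant measure of maximal entropy.
\end{Th}

The proof also applies to the ice model. Here the graphs need not be bipartite, and only the limit has to be vertex-transitive. The convergence of the entropy in this model is due to F. Bencs, M. Borb\'enyi and P. Csikv\'ari \cite{bbc}.

\begin{Th}\label{euler}
Let $G_i$ be graphs with even and uniformly bounded degrees, which Benjamini--Schramm converge to an infinite vertex-transitive graph $L$ that is not two-ended. Then the uniform random Eulerian orientation of $G_i$ converges locally, and the limit depends only on $L$.
\end{Th}

\subsection{Infinite paths and the matching measure near zero}
Let $p(L,t)$ be the density of covered vertices when each edge has activity $t$. Theorem~\ref{Csikvari} rests on the inequality $t(1-p(L,t))^2\leq (d-1)/d^2$. Csikv\'ari \cite{csi} observed that this has the right order if $\rho_L$ has a density which is bounded below near $0$. We give an exact criterion.

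\begin{Th}\label{paths}
Let $L$ be as in Theorem~\ref{main}. If the union of two independent samples of $\mu_L$ contains an infinite path with positive probability, then
$$\liminf_{t\to\infty}t(1-p(L,t))^2>0.$$
Otherwise $t(1-p(L,t))^2\to0$.
\end{Th}

Section~\ref{prelim} sets up the notation and states Theorem~\ref{optimal}, from which the theorems above will follow. Section~\ref{lines} shows that two matchings of maximal entropy cannot both avoid edges that lie near long paths of their union. In Section~\ref{shuffle} we exchange the two matchings along these paths, and settle the nonamenable case. The amenable case is in Section~\ref{amenable}. Section~\ref{proofs} completes the proofs, and Section~\ref{degenerate} discusses the hypotheses.

Exchanging two configurations along infinite components without losing entropy is Sheffield's cluster swapping \cite{she}; it was used for non-planar dimers in \cite{csw}. Other borrowed ideas are credited where they appear.

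\section{Preliminaries and basic notions}\label{prelim}

Until Section~\ref{proofs}, $L=(V,E)$ is an infinite connected $d$--regular bipartite graph, with colour classes $A$ and $B$, whose automorphism group has finitely many orbits. The $G_i$ are finite bipartite graphs of bounded degree converging to $L$, and $n=v(G_i)$. In particular $L$ is unimodular, and the limiting frequencies of its orbits do not depend on $(G_i)$, see \cite{al}. We often drop the index $i$, and we pass to subsequences freely.

The set of edges spanned by a vertex set $\Lambda$ is $E(\Lambda)$, and $B_r(\cdot)$ is a ball. The letters $H$ and $I$ stand for entropy and mutual information, and $h$ for the binary entropy function. A random subset of $V(G_i)$ or $E(G_i)$ of expected size $o(n)$ has entropy $o(n)$.

\subsection{Local limits}
Let $W$ be a finite connected subgraph of $L$. By compactness there is an $R$ such that any isomorphism from the $R$-neighbourhood of $W$ onto the $R$-neighbourhood of its image in $L$ agrees on $W$ with an automorphism. An \emph{embedding} of $W$ in $G_i$ is a map $\phi$ which extends to an isomorphism of $R$-neighbourhoods.

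If $W\subset W'$, then all but $o(n)$ embeddings of $W$ have the same number of extensions to $W'$. So, for uniform random $\phi$, the limit laws of $\phi^{-1}(M_i)$ are consistent. They define an automorphism-invariant measure on subsets of $E$, the local limit. Given a further random variable $Y_i$, we may also take the limit in distribution of the conditional law of $\phi^{-1}(M_i)$ given $(\phi,Y_i)$. This is a random measure with invariant law, which we call the \emph{limit of $M_i$ given $Y_i$}.

\subsection{Weighted matchings}
Give a finite bipartite graph $G$ positive edge weights $w_e$ and positive vertex activities $a_v$, and let
$$Z(G)=\sum_M\ \prod_{e\in M}w_e\prod_{v\notin V(M)}a_v,\qquad r_v=\frac{Z(G-v)}{Z(G)},$$
where $M$ runs over all matchings. In the associated random matching, $v$ is uncovered with probability $a_vr_v$. Let $p_e$ be the probability that $e$ is used. Every random matching $M$ satisfies the variational inequality
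\begin{equation}\label{var}
\ln Z(G)\geq H(M)+\E\sum_{e\in M}\ln w_e+\E\sum_{v\notin V(M)}\ln a_v .
\end{equation}

\begin{Lemma}\label{ineq}
(a) For an edge $uv$,
$$\frac{p_{uv}}{w_{uv}}-r_ur_v=\sum_{P}\Big(\frac{Z(G-V(P))}{Z(G)}\Big)^2\prod_{e\in P}w_e\geq0,$$
where $P$ runs over the paths from $u$ to $v$.\\
(b) If $uv$ and $u'v$ are edges, then $w_{u'v}r_{u'}\geq w_{uv}p_{u'v}r_u$.
\end{Lemma}

\begin{proof}
Part (a) is the identity of Heilmann and Lieb \cite{hei} for a bipartite graph. Part (b) is a variant of an inequality in \cite{jsv}. It is trivial for $u=u'$. Otherwise it says
$$w_{uv}Z(G-u)Z(G-\{v,u'\})\leq Z(G)Z(G-u').$$
Superimpose a matching of $G-u$ and one of $G-\{v,u'\}$, recording uncovered vertices by pendant half-edges, and add $uv$. Now $u'$ has degree one and every other vertex has degree two. Recolour the component of $uv$ alternately, so that the result is a matching of $G$ together with a matching of $G-u'$. This map preserves weights. It is injective, because after deleting $uv$ the colours on the paths ending at $u$ and $v$ are forced.
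\end{proof}

Write $Z(G,x)$ for $Z(G)$ when $w\equiv1$ and $a\equiv x$. By \cite{ach,bls},
$$F(x):=\lim_{i\to\infty}\frac{\ln Z(G_i,x)}{n}=\frac12\int\ln(x^2+z^2)\,d\rho_L(z).$$
Moreover, the law of the associated matching near a vertex is determined, up to an ar\-bi\-trar\-i\-ly small error, by a large ball around that vertex. Its limit is $\nu_x$. The density of uncovered vertices is $xF'(x)$, which increases with $x$. Put
$$\lambda=F(0+)=\int\ln|z|\,d\rho_L(z).$$
Our standing assumption is that, for some constant $C$,
\begin{equation}\label{linear}
\lambda>-\infty\qquad\text{and}\qquad F(x)\leq\lambda+Cx\quad\text{for all }x>0.
\end{equation}

\begin{Def}
A sequence of random matchings $M_i$ of $G_i$ is \emph{optimal} if the expected number of uncovered vertices is $o(n)$ and $H(M_i)\geq\lambda n-o(n)$.
\end{Def}

By \eqref{var}, the first condition forces $H(M_i)\leq\lambda n+o(n)$. Hence, if $M_i$ is optimal and $I(M_i;Y_i)=o(n)$, then $M_i$ remains optimal after conditioning on a value of $Y_i$ outside an exceptional set of probability $o(1)$. We call such values \emph{typical}.

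Letting $x\to0$ slowly with $i$, we see that every limit point of $\nu_x$ is the local limit of an optimal sequence on $(G_i)$. The result we are going to prove is the following.

\begin{Th}\label{optimal}
Suppose that \eqref{linear} holds and $L$ is not two-ended. Then $\mu_L=\lim_{x\to0}\nu_x$ exists, and every optimal sequence converges locally to $\mu_L$. If $L$ is amenable, then $\mu_L$ is tail trivial.
\end{Th}

\subsection{Gibbs measures}
A random perfect matching of $L$ is \emph{Gibbs} if, for every finite $\Lambda$, given its edges outside $E(\Lambda)$, it is uniform among the possible completions. The next lemma is a version of the Lanford--Ruelle theorem \cite{lr}.

\begin{Lemma}\label{gibbs}
If $M_i$ is optimal and $I(M_i;Y_i)=o(n)$, then the limit of $M_i$ given $Y_i$ is almost surely Gibbs.
\end{Lemma}

\begin{proof}
Let $N_\Lambda(M)$ count the ways to replace $M\cap E(\Lambda)$ by a matching in $E(\Lambda)$ with the same vertex set. If the claim fails, there are $\varepsilon>0$, a finite $\Lambda$, and a finite $W$ containing the neighbourhood of $\Lambda$, such that with positive probability the limit satisfies
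$$H\big(M\cap E(\Lambda)\ \big|\ M\cap (E(W)\setminus E(\Lambda))\big)<\E\ln N_\Lambda(M)-\varepsilon .$$
For some typical value of $Y_i$, this inequality then holds at linearly many disjoint embeddings of $W$. Resampling uniformly in all the corresponding copies of $\Lambda$ keeps the covered vertices and raises the entropy by a linear amount. This is impossible.
\end{proof}

\subsection{Pairs of matchings}
We identify matchings with their indicator functions. For perfect matchings $M_1,M_2$ of $L$, the components of $M_1+M_2$ are doubled edges, cycles, and doubly infinite paths. We call the last kind \emph{lines}.

To \emph{switch} a component is to exchange $M_1$ and $M_2$ on it. The \emph{shuffle} of a pair is obtained by switching each component independently with probability $1/2$. We write $\mathrm{Sh}$ for this operation on laws. On a finite graph the shuffle is uniform among the pairs with the given sum, so shuffling does not decrease entropy.

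A product $\omega_1\otimes\omega_2$ of Gibbs measures is invariant under switching finite components. Therefore
\begin{equation}\label{nolines}
\text{if $\omega_1\otimes\omega_2$ has no lines a.s., then $\omega_1=\omega_2$ and $\mathrm{Sh}(\omega_1\otimes\omega_2)=\omega_1\otimes\omega_2$.}
\end{equation}
Let $\omega_1*\omega_2$ be the law of $M_1+M_2$ under $\omega_1\otimes\omega_2$, and let $\omega(e)$ be the probability of the edge $e$ under $\omega$.

\begin{Lemma}\label{factor}
Let $\omega_1,\omega_2,\alpha,\beta$ be probability measures on the perfect matchings of $L$. If $\alpha*\beta=\omega_1*\omega_2$ and $\omega_1(e)+\omega_2(e)>0$ for all $e$, then $\{\alpha,\beta\}=\{\omega_1,\omega_2\}$.
\end{Lemma}

\begin{proof}
Let $\Lambda$ be a finite connected vertex set. For a measure $\omega$, let $g_\omega=\E_\omega\prod z_e$, the product being over the edges of the matching which meet $\Lambda$. Then $g_\alpha g_\beta=g_{\omega_1}g_{\omega_2}$. By unique factorization, we can distribute the irreducible factors of $g_{\omega_1}$ and $g_{\omega_2}$ between $g_\alpha$ and $g_\beta$.

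For $v\in\Lambda$, each of the four polynomials is homogeneous of degree one in the variables at $v$. So exactly one factor of $g_{\omega_1}$ and one factor of $g_{\omega_2}$ involve these variables, and $g_\alpha$ receives exactly one of these two factors. Say that $v$ has type $j$ if $g_\alpha$ receives the one from $g_{\omega_j}$.

For $uv\in E(\Lambda)$, some factor contains $z_{uv}$, and hence $u$ and $v$ have the same type. Thus the type is constant on $\Lambda$, and $\{g_\alpha,g_\beta\}=\{g_{\omega_1},g_{\omega_2}\}$. Now let $\Lambda$ exhaust $V$.
\end{proof}

\section{Long paths and unused edges}\label{lines}

In this section $M^1$ and $M^2$ are independent optimal sequences, and $S\subseteq E(G_i)$ is a deterministic set with $\E|S\cap M^j|=o(n)$ for $j=1,2$. We fix $\ell_i\to\infty$, and call an edge \emph{long} if it belongs to a component of $M^1+M^2$ with more than $\ell_i$ edges. We first show that long edges make it cheap to leave vertices uncovered.

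\begin{Lemma}\label{cut}
Let $E_0$ be a matching of $G_i$, and let $m$ be the expected number of long edges in $E_0$. Fix $0<x<1$. Suppose that $w_e=1$ for $e\notin S$, that $a_v\geq x^2$ for all $v$, and that $a_ua_v\geq x^2$ for $uv\in E_0$. Then, uniformly in the weights,
$$\ln Z(G_i)\geq\lambda n+m\ln(1+x)-o(n).$$
\end{Lemma}

\begin{proof}
Delete from $M^1,M^2$ the edges of $S$ and one edge of every cycle longer than $\ell_i$. Let $X$ be the set of vertices now missed by at least one of the two matchings; then $\E|X|=o(n)$. Form a set $T$ by choosing, independently with probability $\varepsilon=x/(1+x)$, each edge of $E_0$ which lies on a path component and is disjoint from $X$. Then
$$H(T)\geq H(T\mid M^1,M^2)=m'h(\varepsilon),\qquad \E|T|=\varepsilon m',$$
where $m'\geq m-o(n)$.

Delete the edges of $T$, and switch every second piece along each path, by a rule depending only on $T$ and $M^1+M^2$. Call the result $(N^1,N^2)$. Each edge of $T$ has one endpoint missed by $N^1$ only, and the other missed by $N^2$ only. So either matching, together with $X$, determines $T$. Also, $(N^1,N^2,T)$ determines $(M^1,M^2)$. Therefore
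\begin{align*}
H(N^1)+H(N^2)&\geq H(N^1,T)+H(N^2,T)-o(n)\\
&\geq H(N^1,N^2,T)+H(T)-o(n)\\
&\geq2\lambda n+2m'h(\varepsilon)-o(n).
\end{align*}
Adding \eqref{var} for $N^1$ and $N^2$ gives
$$2\ln Z(G_i)\geq2\lambda n+2m'\big(h(\varepsilon)+\varepsilon\ln x\big)-o(n).$$
Finally, $h(\varepsilon)+\varepsilon\ln x=\ln(1+x)$.
\end{proof}

\begin{Prop}\label{support}
For every $R$, the expected number of long edges within distance $R$ of $S$ is $o(n)$.
\end{Prop}

\begin{proof}
Suppose not. As the degrees are bounded, there is a matching $E_0$ of edges within distance $R$ of $S$ for which $m\geq cn$. We take $x$ small, and then $i$ large. All constants below are independent of $x$ and $i$. The plan is to show that the weight of $S$ affects $\ln Z(G_i)$ by more than \eqref{linear} allows.

\emph{Choice of weights.} Let $(y,w,b)\in[0,x]\times[\frac12,1]\times[x^2,2x^2]$. Give weight $w$ to the edges of $S$ and weight $1$ to the others. For $e=uv\in E_0$ put
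$$a_u=b+y\exp(s_e),\qquad a_v=b+y\exp(-s_e),\qquad\text{where } |s_e|\leq2\ln(1/x).$$
All other vertices get activity $b$. Let $\Psi(y,w,b)$ be the minimum of $\ln Z(G_i)$ over the $s_e$. This function is Lipschitz and increasing in each variable. Where it is differentiable, its partial derivatives are those of $\ln Z(G_i)$ at any minimizer.

By \eqref{var} and \eqref{linear},
$$\lambda n-o(n)\leq\Psi\leq\lambda n+O(xn),\qquad\Psi(0,w,b)\leq\lambda n+O(x^2n).$$
By Lemma~\ref{cut}, $\Psi(x,w,b)\geq\lambda n+cn\ln(1+x)-o(n)$. So the average of $\partial_y\Psi$ over the box is at least $cn/2$, while the averages of $\partial_w\Psi$ and $b\,\partial_b\Psi$ are $O(xn)$.

Consider the contribution $\exp(s_e)r_u+\exp(-s_e)r_v$ of $e=uv$ to $\partial_y\Psi$. If the minimizing $s_e$ is interior, the two terms are equal. If $s_e=2\ln(1/x)$, the first term is at most the second, which is at most $br_v$. The other endpoint is symmetric. In all cases the contribution is at most
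$$2\sqrt{r_ur_v}+2b(r_u+r_v).$$
Here $r_ur_v\leq2$ by Lemma~\ref{ineq}(a), and $br_v\leq1$. In particular $\partial_y\Psi=O(n)$. By Markov's inequality we can therefore fix a point of differentiability at which
$$\partial_y\Psi\geq cn/4,\qquad\partial_w\Psi=O(xn),\qquad b\,\partial_b\Psi=b\sum_vr_v=O(xn).$$
At this point, using Lemma~\ref{ineq}(a) once more,
\begin{equation}\label{clash}
\sum_{uv\in E_0}\sqrt{r_ur_v}\geq\frac{cn}{10},\qquad\sum_{uv\in S}r_ur_v\leq\partial_w\Psi=O(xn).
\end{equation}
The expected number of uncovered vertices is $y\,\partial_y\Psi+b\,\partial_b\Psi=O(xn)$. All activities lie in $[x^2,2/x]$, so expanding $Z(G_i)$ at $v$ gives $|\ln r_v|=O(\ln(1/x))$ for every $v$.

\emph{The function $\ln r$ has bounded mean gradient.} Consider
$$\Sigma=\sum_v\ \sum_{u\sim v}\ \sum_{u'\sim v}p_{u'v}(\ln r_{u'}-\ln r_u).$$
If every vertex had degree $d$ and were always covered, the coefficient of each $\ln r_u$ would vanish. Hence $|\Sigma|=O(xn\ln(1/x))+o(n)=O(n)$. By Lemma~\ref{ineq}(b), each term of $\Sigma$ is at least $p_{u'v}\ln(p_{u'v}/2)\geq-1$. So the absolute values of the terms also add up to $O(n)$.

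Apart from $O(xn)$ exceptions, every vertex $v$ has a neighbour $u'$ with $p_{u'v}\geq1/(2d)$. Comparing any two neighbours of $v$ with $u'$, and using the bound on $|\ln r|$ at the exceptions, we obtain
$$\sum_v\ \sum_{u_1,u_2\sim v}|\ln r_{u_1}-\ln r_{u_2}|=O(n).$$
Thus $g(uv)=\ln(r_ur_v)$ satisfies $\sum|g(e)-g(e')|=O(n)$, the sum being over adjacent edges.

By the first part of \eqref{clash}, $g$ is bounded below on linearly many edges of $E_0$. Join each of them to $S$ by a path of length at most $R$. No edge is used by more than a bounded number of these paths. It follows that $g$ is bounded below on linearly many edges of $S$. For small $x$ this contradicts the second part of \eqref{clash}.
\end{proof}

\section{Shuffling and nonamenable graphs}\label{shuffle}

The next proposition says that switching the components independently has the same effect as tossing a single coin.

\begin{Prop}\label{exchange}
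Let $M^1,M^2$ be independent optimal sequences. There is an invariant random pair $(\omega_1,\omega_2)$ of Gibbs measures such that, along a subsequence, $(M^1,M^2)$ converges locally to $\E(\omega_1\otimes\omega_2)$, and almost surely
\begin{equation}\label{coin}
\mathrm{Sh}(\omega_1\otimes\omega_2)=\tfrac12(\omega_1\otimes\omega_2+\omega_2\otimes\omega_1).
\end{equation}
\end{Prop}

\begin{proof}
\emph{Step 1: conditioning.} Call a finite-valued $Y$ \emph{cheap} for $M$ if $I(M;Y)=o(n)$. Fix $o\in V$ and put
$$\mathcal{H}(M\mid Y)=\sum_{r\geq1}\frac{2^{-r}}{|E(B_r(o))|}\,\E_\phi H(\phi^{-1}(M)\mid Y),$$
where $\phi$ is a uniform embedding of $B_r(o)$; a term is zero if there is none.

Along a subsequence, the infimum of $\mathcal{H}(M\mid Y)$ subject to $I(M;Y)\leq\varepsilon n$ converges for every rational $\varepsilon>0$. Letting $\varepsilon\to0$ slowly, we find a cheap $Y$ whose limiting value of $\mathcal{H}$ no cheap variable can improve. By Pinsker's inequality, if $(Y,Y')$ is cheap, then the conditional laws of $\phi^{-1}(M)$ given $Y$ and given $(Y,Y')$ are asymptotically equal.

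Choose such variables $Y^1$ for $M^1$ and $Y^2$ for $M^2$, independently. Put $Y=(Y^1,Y^2)$, and let $\omega_1\otimes\omega_2$ be the limit of the pair given $Y$. If $H(Y')=o(n)$, then $(Y,Y',M^2)$ is cheap for $M^1$, and $(Y,Y')$ is cheap for $M^2$. Consequently
\begin{equation}\label{pure}
\text{the limit of $(M^1,M^2)$ given $(Y,Y')$ is still $\omega_1\otimes\omega_2$.}
\end{equation}

\emph{Step 2: the support.} By Lemma~\ref{gibbs}, $\omega_1$ and $\omega_2$ are Gibbs. If $\omega_1\otimes\omega_2$ has no lines, \eqref{coin} follows from \eqref{nolines}. We claim that otherwise, almost surely, $\omega_1(e)+\omega_2(e)>0$ for all $e$.

If not, there are edges $e,f$ such that, with positive probability, $\omega_1(e)=\omega_2(e)=0$ while $f$ has a positive chance to lie on a line. Let $S$ consist of the edges of $G_i$ whose two conditional probabilities given $Y$ are at most $\eta_i$. If $\eta_i\to0$ and $\ell_i\to\infty$ slowly enough, then for some typical value of $Y$ there are, in expectation, linearly many long edges within bounded distance of $S$. This contradicts Proposition~\ref{support}.

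\emph{Step 3: the shuffled pair is conditionally independent.} Delete each edge of $G_i$ from both matchings with probability $\varepsilon_i$, and shuffle. Call the result $(N^1,N^2)$. For a fixed deletion probability the components have exponential tails, so this operation is continuous under local limits. Hence, if $\varepsilon_i\to0$ slowly enough, the limit of $(N^1,N^2)$ given $Y$ is $\mathrm{Sh}(\omega_1\otimes\omega_2)$.

We have $H(N^1,N^2\mid Y)\geq2\lambda n-o(n)$ and $H(N^j)\leq\lambda n+o(n)$. So $I(N^1;N^2\mid Y)\leq\delta_i n$ for some positive $\delta_i\to0$.

We now use the pinning argument of \cite{mon,ckpz}. Take $k=\lceil\sqrt{\delta_i}\,n\rceil$ independent uniform embeddings $\phi_1,\dots,\phi_k$ of $B_r(o)$, where $r\to\infty$ slowly. Put $X_l^j=\phi_l^{-1}(N^j)$ and $X_l=(X_l^1,X_l^2)$. For every choice of the embeddings, the chain rule gives
$$\sum_{l=1}^kI(X_l^1;X_l^2\mid Y,X_1,\dots,X_{l-1})\leq I(N^1;N^2\mid Y).$$
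So we can fix $l$ and $\phi_1,\dots,\phi_{l-1}$ such that the $l$-th term, averaged over $\phi_l$, is at most $\sqrt{\delta_i}$. The variable $Y'=(X_1,\dots,X_{l-1})$ has entropy $o(n)$. The limit of $(N^1,N^2)$ given $(Y,Y')$ is then a product $\alpha\otimes\beta$, and
$$\E(\alpha\otimes\beta\mid\omega_1,\omega_2)=\mathrm{Sh}(\omega_1\otimes\omega_2).$$

The sums $N^1+N^2$ and $M^1+M^2$ differ on $o(n)$ edges, so \eqref{pure} gives $\alpha*\beta=\omega_1*\omega_2$. In the remaining case of Step 2, Lemma~\ref{factor} now shows that $\mathrm{Sh}(\omega_1\otimes\omega_2)$ is a mixture of $\omega_1\otimes\omega_2$ and $\omega_2\otimes\omega_1$. It is symmetric in the two coordinates, which proves \eqref{coin}.
\end{proof}

\begin{Prop}\label{nonamenable}
If $L$ is nonamenable, then $\omega_1=\omega_2$ almost surely in Proposition~\ref{exchange}.
\end{Prop}

\begin{proof}
Let $O$ be an orbit of vertices and $o\in O$. Joining the vertices of $O$ within a large fixed distance gives a connected nonamenable graph. The transition matrix $Q$ of its simple random walk has norm $\varrho<1$ on $\ell^2(O)$, see \cite{lp}.

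Fix $r$. For $y\in O$, let $\Delta(y)$ be the total variation distance between $\omega_1$ and $\omega_2$ on $B_r(y)$. Choose an event $X_y$ on this ball with $\omega_1(X_y)-\omega_2(X_y)=\Delta(y)$, and put
$$D_y=1_{X_y}(M_1)-1_{X_y}(M_2),\qquad D=\sum_yQ^k(o,y)D_y .$$
Under $\omega_1\otimes\omega_2$ the mean of $D$ is $\sum_yQ^k(o,y)\Delta(y)$. By \eqref{coin}, shuffling does not change the mean of $D^2$.

Write $y\leftrightarrow z$ if some component of $M_1+M_2$ meets both $B_r(y)$ and $B_r(z)$. If there is no such component, the average of $D_yD_z$ over the shuffle is zero. Taking expectations also over $(\omega_1,\omega_2)$, we get
$$(\E\Delta(o))^2\leq\E D^2\leq\sum_zQ^{2k}(o,z)\,\P(o\leftrightarrow z).$$

We bound the right side by an argument of O. Schramm, see \cite{koz}. Delete edges independently with a small probability, so that all components become finite. For each component let $K$ be the set of vertices of $O$ within distance $r$ of it. At most $|B_r(o)|$ of these sets contain $o$. By the mass transport principle,
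$$\E\sum_{K\ni o}\sum_{z\in K}Q^{2k}(o,z)=\E\sum_{K\ni o}\frac{\langle 1_K,Q^{2k}1_K\rangle}{|K|}\leq|B_r(o)|\,\varrho^{2k}.$$
Let the deletion probability tend to $0$, and then $k\to\infty$. We obtain $\E\Delta(o)=0$ for every $r$.
\end{proof}

\section{Amenable graphs}\label{amenable}

On an amenable graph a single line can have positive density, and then \eqref{coin} does not force $\omega_1=\omega_2$. This happens on $\mathbb{Z}$. The purpose of this section is to exclude it when $L$ has one end.

\begin{Prop}\label{tail}
If $L$ is amenable and one-ended, then the local limit $\mu$ of an optimal sequence is tail trivial.
\end{Prop}

Throughout the section $(M_1,M_2)$ has law $\mu\otimes\mu$, and $U=M_1+M_2$. By Lemma~\ref{gibbs}, $\mu$ is Gibbs. Let $\omega(M)$ be the conditional law of $M$ given its tail. It is a Gibbs measure, obtained as the limit of the uniform completions of $M$ along an exhaustion of $V$, see \cite{geo}. We give it the same value on every edge set that differs from $M$ in finitely many edges. We have to prove that $\omega(M_1)=\omega(M_2)$ almost surely.

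\subsection{A line that exchanges the phases}

\begin{Lemma}\label{pivot}
The law $\mu\otimes\mu$ is invariant under shuffling, and the unordered pair $\{\omega(M_1),\omega(M_2)\}$ is almost surely a function of $U$.
\end{Lemma}

\begin{proof}
Let $\Lambda_j$ be connected F{\o}lner sets. The graphs they span converge to $L$. For large $j$ the orbits have nearly the same frequencies in $\Lambda_j$ as in $G_i$. So a uniform embedding of $\Lambda_j$ covers all but $o(n)$ vertices of $G_i$ with nearly equal probabilities. Shearer's inequality, applied to the partners of the vertices, now shows that the restrictions of $\mu$ to $E(\Lambda_j)$ form an optimal sequence.

Two independent copies of this sequence converge to $\mu\otimes\mu$. Taking expectations in \eqref{coin} gives the first claim.

Next we show that $\omega(M_1)*\omega(M_2)$ is a function of $U$. It is the conditional law of $U$ given the tail $\sigma$-field $\mathcal{T}$ of the pair. Let $W$ be a finite edge set inside a ball $W'$. Place $k\geq c|\Lambda_j|$ disjoint copies of $W'$ in $\Lambda_j$, and let $X$ be the restriction of $U$ to the corresponding copies of $W$. Mark restrictions to $E\setminus E(\Lambda_j)$ by ``out''. The chain rule gives
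\begin{align*}
H(X\mid U^{\rm out})&\geq k\,H\big(U|_W\ \big|\ U|_{E\setminus E(W')}\big),\\
H(X\mid M_1^{\rm out},M_2^{\rm out})&\leq k\,H(U|_W\mid\mathcal{T}).
\end{align*}
By the Gibbs property, $(M_1^{\rm out},M_2^{\rm out})$ affects $X$ only through the edges leaving $\Lambda_j$. So the two left sides differ by $o(|\Lambda_j|)$. Let $j\to\infty$, and then let $W'$ grow. We find that $U|_W$ has no more entropy given the tail of $U$ than given the larger $\sigma$-field $\mathcal{T}$. Hence the two conditional laws agree.

Finally, if $\omega(M_1)\neq\omega(M_2)$, then almost surely every edge has positive probability under one of these measures. Otherwise, by \eqref{nolines}, with positive probability some edge $e$ has probability zero under both while some edge $f$ lies on a line. Condition on typical values of $M_1,M_2$ on the edges leaving $\Lambda_j$, and let $S$ be the set of edges of $E(\Lambda_j)$ which then have probability zero in both matchings. This set contains every edge of $E(\Lambda_j)$ that has probability zero under $\omega(M_1)$ and $\omega(M_2)$. We get a contradiction with Proposition~\ref{support}.

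The second claim now follows from Lemma~\ref{factor}.
\end{proof}

Assume from now on that $\omega(M_1)\neq\omega(M_2)$ with positive probability. Given $U$, the colourings of its components are independent fair coins. When the two measures differ, let $\xi=\pm1$ record which of them is $\omega(M_1)$. This is an odd function of the coins, determined by $U$ up to sign.

Choose a finite set $J$ of components with probability $\widehat\xi(J)^2$, the square of the Fourier--Walsh coefficient. As $\xi$ is odd, $J$ is not empty. Let $\gamma$ be a uniform element of $J$. If the two measures are equal, put $\gamma=\emptyset$. Let $(\widetilde M_1,\widetilde M_2)$ be obtained by switching $\gamma$.

The construction is invariant, and the conditional law of $\gamma$ depends only on $U$. So $(\widetilde M_1,\widetilde M_2)$ also has law $\mu\otimes\mu$. The coin of $\gamma$ has positive influence on $\xi$. Hence the invariant event
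$$\mathcal{G}=\{\omega(\widetilde M_1)=\omega(M_2)\neq\omega(M_1)=\omega(\widetilde M_2)\}$$
has positive probability. On this event $\gamma$ is a line.

\subsection{Switching a segment}
Direct the edges of $M_1$ from $A$ to $B$, and those of $M_2$ from $B$ to $A$. Every component is then directed, and switching reverses it. Let $e=uv$ and $f=u'v'$ be disjoint edges with $u,u'\in A$. Write $e\prec f$ if they lie on one line and $e$ comes first.

On this event, delete $e$ and $f$ and switch the segment between them. The result $(M_1',M_2')$ consists of a perfect matching of $L-\{u,v'\}$ and a perfect matching of $L-\{u',v\}$. We show that these two share only a bounded amount of information, however far apart $e$ and $f$ are. The injection at the end of the proof is of the kind used by C. Kenyon, D. Randall and A. Sinclair \cite{krs}.

\begin{Lemma}\label{key}
For any measurable maps $\Phi_1,\Phi_2$ from edge sets to a finite set,
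$$\sum_j\sqrt{\P\big(e\prec f,\ \Phi_1(M_1')=\Phi_2(M_2')=j\big)}\leq1 .$$
\end{Lemma}

\begin{proof}
Let $\Lambda$ be a finite set containing $u,v,u',v'$ and their neighbours. We define a finite measure $\sigma_1$ as follows. Sample $M$ from $\mu$ and keep its edges outside $E(\Lambda)$. Then give mass $1/N_\Lambda(M)$ to each completion inside $E(\Lambda)$ to a perfect matching of $L-\{u,v'\}$. Define $\sigma_2$ in the same way for $L-\{u',v\}$.

On the event that the segment lies in $E(\Lambda)$, the map $(M_1,M_2)\mapsto(M_1',M_2')$ is injective and changes only edges of $E(\Lambda)$. By the Gibbs property, the image measure is at most $\sigma_1\otimes\sigma_2$. By the Cauchy--Schwarz inequality, and by letting $\Lambda$ grow, it is enough to show that the total masses satisfy $|\sigma_1||\sigma_2|\leq1$.

Let $U^{\rm out}$ be the restriction of $U$ to $E\setminus E(\Lambda)$. Finitely many of its components are paths with an endpoint; we call them \emph{arms}. Condition on $U^{\rm out}$ and on the colouring of its other components. This leaves a finite set $\mathcal{X}$ of possible pairs $(M_1,M_2)$. We claim that the conditional law on $\mathcal{X}$ is uniform.

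Indeed, in each element of $\mathcal{X}$ the lines pair up the infinite arms. The union of two such pairings consists of even cycles. So we can direct the infinite arms in such a way that both pairings join incoming arms to outgoing ones. Thus any two elements of $\mathcal{X}$ differ in only finitely many edges once suitable lines have been switched in each. Switching the component through a given vertex preserves $\mu\otimes\mu$ by Lemma~\ref{pivot}. Exchanging two given completions on a finite set preserves it by the Gibbs property. These countably many involutions connect any two elements of $\mathcal{X}$, which proves the claim.

Define $\mathcal{X}^*$ like $\mathcal{X}$, but with perfect matchings of $L-\{u,v'\}$ and $L-\{u',v\}$. For a colouring $\kappa$ of the arms, let $N(\kappa)$ and $N^*(\kappa)$ count its extensions in $\mathcal{X}$ and $\mathcal{X}^*$. By the claim, $\kappa$ has conditional probability $N(\kappa)/|\mathcal{X}|$. Hence
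$$|\sigma_1||\sigma_2|=\E\frac{N^*(\kappa)}{N(\kappa)}\leq\E\frac{|\mathcal{X}^*|}{|\mathcal{X}|}.$$
Add $e$ and $f$ to the sum of a pair in $\mathcal{X}^*$. We get a $2$--regular multigraph, without odd cycles since $L$ is bipartite. Recolouring the components of $e$ and $f$ alternately gives an element of $\mathcal{X}$. The original pair can be recovered, because the colours on the paths ending at $u,v,u',v'$ are forced. So $|\mathcal{X}^*|\leq|\mathcal{X}|$.
\end{proof}

\subsection{Proof of Proposition~\ref{tail}}
We find, on the event $\mathcal{G}$, more common information than Lemma~\ref{key} permits. Let $\Gamma$ be the group of automorphisms which preserve $A$. We begin with two observations.

(i) Let $\Gamma_0\leq\Gamma$ have finite index, and let $\mathcal{G}_0\subseteq\mathcal{G}$ be a $\Gamma_0$-invariant event of positive probability. Fix an edge $e_0$ with $\theta=\P(\mathcal{G}_0,\,e_0\in\gamma)>0$, and put $k=\lceil4/\theta\rceil$. Take any $k$ edges of the orbit $\Gamma_0e_0$. With probability at least $\theta-2/k$, the event $\mathcal{G}_0$ holds and at least three of them lie on $\gamma$. So there are $e,g,f\in\Gamma_0e_0$, as far from each other as we wish, for which
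$$\mathcal{K}=\mathcal{G}_0\cap\{g\in\gamma,\ e\prec g\prec f\}$$
has probability at least $c=\theta/(2k^3)$. By invariance we may take $g=e_0$.

(ii) Let $W$ be a ball around $e_0$, and let $\varepsilon>0$. For some $R$, except with probability $\varepsilon$, the shortest subpath of $\gamma$ containing all its edges in $W$ stays within distance $R$ of $e_0$. In that case, if $e\prec f$ lie on $\gamma$ at distance more than $R$ from $e_0$, then $(M_1',M_2')$ agrees on $W$ either with $(\widetilde M_1,\widetilde M_2)$ or with $(M_1,M_2)$. The first happens if the segment has an edge in $W$, and the second if it has none. The same holds for each image of $W$ under $\Gamma$.

\medskip
\emph{Case 1: with positive probability, $\mathcal{G}$ holds and $\omega(M_2)$ is not an atom of its distribution.} Let $\mathcal{G}_0$ be this event, and $\Gamma_0=\Gamma$. Divide the non-atoms into finitely many classes of probability at most $c^2/9$, and put the atoms in one further class. Let $\Phi_2(M)$ be the class of $\omega(M)$. Choose $\Phi_1$, depending only on a ball $W$ around $e_0$, with $\mu(\Phi_1\neq\Phi_2)\leq c/4$.

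Apply (ii) with $\varepsilon=c/4$, and then (i). On a part of $\mathcal{K}$ of probability at least $c/2$,
$$\Phi_1(M_1')=\Phi_1(\widetilde M_1)=\Phi_2(\widetilde M_1)=\Phi_2(M_2)=\Phi_2(M_2').$$
So the probabilities in Lemma~\ref{key} that belong to classes of non-atoms add up to at least $c/2$, and each is at most $c^2/9$. The sum of their square roots is at least $3/2$, a contradiction.

\medskip
\emph{Case 2: there are atoms $\alpha\neq\beta$ such that}
$$\mathcal{G}_0=\mathcal{G}\cap\{\omega(M_1)=\alpha,\ \omega(M_2)=\beta\}$$
\emph{has positive probability.} By the symmetry between $M_1$ and $M_2$, this holds whenever Case 1 does not. Atoms have finite orbits, so the common stabilizer $\Gamma_0$ of $\alpha$ and $\beta$ has finite index. This time the common information is the shape of the segment.

Fix $q$ with $2^{-q}<c^2/9$, and a small $\varepsilon>0$. Let $\tau$ be a $\{0,1\}$-valued function of finitely many edges which equals the indicator of $\omega(M)=\beta$ except with $\mu$-probability $\varepsilon$. Let every vertex be within distance $R_0$ of the orbit $\Gamma_0e_0$. Let $W$ be a ball around $e_0$ containing the edges on which $\tau$ depends, and also their images under all automorphisms that move $e_0$ by at most $2R_0+3$. Take $R$ from (ii).

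Since $L$ is one-ended, a path which passes through a ball and has both ends far from it can be rerouted around the ball, within a bounded distance. So, if $e,g,f$ in (i) are far enough apart, there is a ray from $g=e_0$ which keeps any prescribed distance from $e$ and $f$. Following it, we find $\psi_0=\mathrm{id},\psi_1,\psi_2,\dots\in\Gamma_0$ such that the edges $\psi_le_0$ tend to infinity in steps of at most $2R_0+3$, always at distance more than $R$ from $e$ and $f$. Put
$$b_l=\tau(\psi_l^{-1}M_1'),\qquad b_l'=1-\tau(\psi_l^{-1}M_2').$$

Apply (ii) to $\psi_lW$, and use the accuracy of the tests number $l$ and $l+1$ on each of $M_1,M_2,\widetilde M_1,\widetilde M_2$. With $\delta=9\varepsilon$, the following hold on $\mathcal{K}$.
\begin{itemize}
\item For each $l$, we have $b_l=b_l'=b_{l+1}$ except with probability $\delta$.
\item We have $b_0=1$ except with probability $\delta$, since $g$ is on the segment.
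\item For large $l$, we have $b_l=0$ except with probability $2\delta$, since the segment is finite.
\end{itemize}
Let $\mathcal{K}'\subseteq\mathcal{K}$ be any event. The sequence $\P(\mathcal{K}',\,b_l=1)$ starts within $\delta$ of $\P(\mathcal{K}')$, moves in steps of at most $\delta$, and is eventually at most $2\delta$. So for some $l$, the value of $b_l$ splits $\mathcal{K}'$ into two parts, each of probability at most $\frac12\P(\mathcal{K}')+2\delta$.

Starting from $\mathcal{K}$ and splitting for $q$ rounds, we get a decision tree with fewer than $2^q$ tests. Its leaves divide $\mathcal{K}$ into parts of probability at most $2^{-q}+4\delta$. Let $\Phi_1(M_1')$ be the leaf reached using the $b_l$, and $\Phi_2(M_2')$ the leaf reached using the $b_l'$. These agree on a part of $\mathcal{K}$ of probability at least $c-2^q\delta$. Lemma~\ref{key} gives
$$c-2^q\delta\leq\sqrt{2^{-q}+4\delta}.$$
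Since $c$ and $q$ do not depend on $\varepsilon$, this is false for small $\varepsilon$. \qed

\section{Proofs of the main theorems}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{optimal}]
Let $\mu$ be a subsequential limit of an optimal sequence, and let $\nu$ be a limit point of $\nu_x$ as $x\to0$. It suffices to show that $\mu=\nu$. Recall that $\nu$ is also the limit of an optimal sequence on the same graphs.

If $L$ is nonamenable, Propositions~\ref{exchange} and~\ref{nonamenable} give $\mu=\E\omega_1=\E\omega_2=\nu$.

If $L$ is amenable, it cannot have infinitely many ends, so it has one. The equal mixture of the two sequences is optimal. By Proposition~\ref{tail}, $\frac12(\mu+\nu)$ is tail trivial, and hence extremal among Gibbs measures \cite{geo}. As $\mu$ and $\nu$ are Gibbs, they are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{Csikvari}, $\lambda\geq0$ and the uniform perfect matchings form an optimal sequence. For activity $x$, vertex-transitivity gives $r_u\to F'(x)$. So Lemma~\ref{ineq}(a) yields
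\begin{equation}\label{HL}
F'(x)^2\leq\nu_x(uv)-\sum_P\nu_x(P)^2\leq1
\end{equation}
for each edge $uv$. Here $P$ runs over the paths from $u$ to $v$, and $\nu_x(P)$ is the probability of containing the perfect matching of $P$. In particular \eqref{linear} holds. Parts (a) and (b) follow from Theorem~\ref{optimal}.

If (c) fails, then along a subsequence there are $e^{-o(n)}\prm(G_i)$ perfect matchings in which the frequency of one fixed marked ball deviates by a fixed amount in one fixed direction. The uniform measure on them is optimal but does not converge to $\mu_L$, a contradiction.

For (d), restrict an invariant measure to F{\o}lner sets. Its entropy per vertex is at most $\lambda$. If it equals $\lambda$, the restrictions are optimal, so the measure is $\mu_L$. We saw in the proof of Lemma~\ref{pivot} that $\mu_L$ attains $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{euler}]
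For a graph $G$ with degrees $2k_v$, define a bipartite graph $G^\circ$ as follows. Take $k_v$ copies of each vertex $v$. For each edge take a new vertex, joined to all copies of both its endpoints. Direct each edge towards the vertex to whose copy it is matched. In this way every Eulerian orientation of $G$ comes from exactly $\prod_vk_v!$ perfect matchings of $G^\circ$.

The graph $L^\circ$ is regular and has finitely many orbits. It has as many ends as $L$, and $G_i^\circ\to L^\circ$. Merging vertices with equal neighbourhoods recovers the subdivision of $L$. So it suffices to check that \eqref{linear} holds for $L^\circ$ and that the uniform perfect matchings of $G_i^\circ$ are optimal. Both follow from
\begin{equation}\label{ice}
\prm(G^\circ)\leq Z(G^\circ,x)\leq(1+Cx)^{v(G^\circ)}\prm(G^\circ),
\end{equation}
where $C$ depends only on the maximum degree.

To prove the upper bound we use A. Schrijver's counting of pairings \cite{sch}. A pairing $\Pi$ of the edges at every vertex decomposes $G$ into $c(\Pi)$ closed trails. Counting the pairings which match incoming with outgoing edges gives $\prm(G^\circ)=\sum_\Pi2^{c(\Pi)}$.

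Fix a set of $j$ vertices, and consider the orientations that are balanced outside it. Each has at least $C_1^{-j}\prod_vk_v!$ pairings which match incoming with outgoing edges outside the set. Each pairing $\Pi$ arises in this way from at most $C_1^j2^{c(\Pi)}$ orientations. So there are at most $C_1^{2j}\prm(G^\circ)/\prod_vk_v!$ such orientations.

A perfect matching of $G^\circ-X$, with fixed directions on the unmatched edges, gives an orientation which is balanced outside a fixed set of at most $2|X|$ vertices. Each orientation arises at most $\prod_vk_v!$ times. Hence $\prm(G^\circ-X)\leq C^{|X|}\prm(G^\circ)$. Summing over $X$ proves \eqref{ice}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{paths}]
With $t=x^{-2}$ we have $t(1-p(L,t))^2=F'(x)^2$.

Suppose that $\mu_L\otimes\mu_L$ has lines with positive probability. It is the limit of two independent optimal sequences, obtained by letting $x\to0$ slowly. If $\ell_i\to\infty$ slowly, some matching $E_0$ contains linearly many long edges in expectation. Lemma~\ref{cut} gives $F(x)-\lambda\geq cx$ for $0<x<1$. Since $F'\leq1$, there is $y\in[cx/2,x]$ with $F'(y)\geq c/2$. Then $xF'(x)\geq yF'(y)\geq c^2x/4$, as required.

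For the converse, let $x\to0$ in \eqref{HL}. By Fatou's lemma,
$$\limsup_{x\to0}F'(x)^2\leq\mu_L(uv)-\sum_P\mu_L(P)^2.$$
For $P\neq uv$, the two perfect matchings of the cycle $P+uv$ have the same probability under the Gibbs measure $\mu_L$. So $\mu_L(P)^2$ is the probability that $uv\in M_1$ and that its component is this cycle. The term $P=uv$ accounts for the doubled edge. The right side is therefore the probability that $uv$ belongs to $M_1$ and lies on a line. It vanishes if there are no lines.
\end{proof}

\section{Degenerate graphs}\label{degenerate}

We show that the assumption on the ends is needed in Theorem~\ref{main}(c),(d) and in Theorem~\ref{optimal}.

\begin{Ex}
Arrange $m\geq3$ copies of $K_{2,2}$ in a ring. Join the second colour class of each copy to the first colour class of the next by two disjoint edges. The resulting graph is $3$--regular, bipartite and vertex-transitive, and it converges to a two-ended graph as $m\to\infty$.

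A perfect matching uses the same number of joining edges between any two consecutive copies. There are $2^m$ perfect matchings for which this number is $0$, there are $2^m$ for which it is $1$, and there is one for which it is $2$. So asymptotically half of the perfect matchings contain no joining edge, and the other half contain $m$ of them. Both families are optimal, and their local limits are different.
\end{Ex}

\begin{Rem}
Vertex-transitivity of the finite graphs was used only through Theorem~\ref{Csikvari}. If $L$ is as in Theorem~\ref{main}, then parts (b) and (c) hold for all bounded degree bipartite graphs $G_i\to L$ with $\ln\prm(G_i)/v(G_i)\to\lambda$. Some such condition is needed: the Aztec diamonds converge to $\mathbb{Z}^2$, but their random perfect matchings are frozen on a positive fraction of the vertices \cite{jps}.
\end{Rem}

\begin{Rem}
The absence of odd cycles was used in Lemmas~\ref{ineq} and~\ref{key}. We do not know whether Theorem~\ref{main} holds for vertex-transitive graphs which are not bipartite.
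\end{Rem}

\begin{thebibliography}{99}

\bibitem{ach} M. Ab\'ert, P. Csikv\'ari and T. Hubai, \textit{Matching measure, Benjamini--Schramm convergence and the monomer-dimer free energy}, J. Stat. Phys. \textbf{161} (2015), 16--34.

\bibitem{al} D. Aldous and R. Lyons, \textit{Processes on unimodular random networks}, Electron. J. Probab. \textbf{12} (2007), 1454--1508.

\bibitem{bbc} F. Bencs, M. Borb\'enyi and P. Csikv\'ari, \textit{Number of Eulerian orientations for Benjamini--Schramm convergent graph sequences}, preprint, 2024.

\bibitem{bls} C. Bordenave, M. Lelarge and J. Salez, \textit{Matchings on infinite graphs}, Probab. Theory Related Fields \textbf{157} (2013), 183--208.

\bibitem{bp} R. Burton and R. Pemantle, \textit{Local characteristics, entropy and limit theorems for spanning trees and domino tilings via transfer-impedances}, Ann. Probab. \textbf{21} (1993), 1329--1371.

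\bibitem{csw} N. Chandgotia, S. Sheffield and C. Wolfram, \textit{Large deviations for the 3D dimer model}, arXiv:2304.08468.

\bibitem{ckpz} A. Coja-Oghlan, F. Krzakala, W. Perkins and L. Zdeborov\'a, \textit{Information-theoretic thresholds from the cavity method}, Adv. Math. \textbf{333} (2018), 694--795.

\bibitem{csi} P. Csikv\'ari, \textit{Matchings in vertex-transitive bipartite graphs}, Israel J. Math. \textbf{215} (2016), 99--134; arXiv:1407.5409.

\bibitem{geo} H.-O. Georgii, \textit{Gibbs Measures and Phase Transitions}, second edition, de Gruyter, 2011.

\bibitem{hei} O. J. Heilmann and E. H. Lieb, \textit{Theory of monomer-dimer systems}, Comm. Math. Phys. \textbf{25} (1972), 190--232.

\bibitem{jsv} M. Jerrum, A. Sinclair and E. Vigoda, \textit{A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries}, J. ACM \textbf{51} (2004), 671--697.

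\bibitem{jps} W. Jockusch, J. Propp and P. Shor, \textit{Random domino tilings and the arctic circle theorem}, arXiv:math/9801068.

\bibitem{krs} C. Kenyon, D. Randall and A. Sinclair, \textit{Approximating the number of monomer-dimer coverings of a lattice}, J. Stat. Phys. \textbf{83} (1996), 637--659.

\bibitem{kos} R. Kenyon, A. Okounkov and S. Sheffield, \textit{Dimers and amoebae}, Ann. of Math. \textbf{163} (2006), 1019--1056.

\bibitem{koz} G. Kozma, \textit{Percolation on a product of two trees}, Ann. Probab. \textbf{39} (2011), 1864--1895.

\bibitem{lr} O. E. Lanford and D. Ruelle, \textit{Observables at infinity and states with short range correlations in statistical mechanics}, Comm. Math. Phys. \textbf{13} (1969), 194--215.

\bibitem{lp} R. Lyons and Y. Peres, \textit{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{mon} A. Montanari, \textit{Estimating random variables from random sparse observations}, European Trans. Telecommun. \textbf{19} (2008), 385--403.

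\bibitem{sch} A. Schrijver, \textit{Bounds on the number of Eulerian orientations}, Combinatorica \textbf{3} (1983), 375--380.

\bibitem{she} S. Sheffield, \textit{Random surfaces}, Ast\'erisque \textbf{304} (2005).

\end{thebibliography}

\end{document}
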